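\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{cite}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Attractive Bose Gases in Rotating Traps:\\ the Gross--Pitaevskii Limit up to Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in a rotating planar trap, which attract each other through a pair potential of range $\eps_N\to0$ and scattering length $e^{4\pi N/a+o(N)}$. No relation between $\eps_N$ and $N$ is imposed, so that the Gross--Pitaevskii regime and the zero-range limit are included. For every $a>0$, we prove that a condensate follows the focusing Gross--Pitaevskii equation during the whole lifespan of the solution. This covers the case $a>a^*:=\|Q\|_2^2$, where $Q$ is the Townes soliton, in which the Hamiltonian is unstable and the condensate may collapse in finite time. For purely attractive potentials we also prove that the ground state energy per particle converges to the Gross--Pitaevskii energy if $a<a^*$, with condensation on the minimizers, and tends to $-\infty$ if $a>a^*$.
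\end{abstract}

\section{Introduction}

When a dilute gas of bosonic atoms is cooled in a trap, almost all atoms come to share one wave function, and form a Bose--Einstein condensate. The sign and the strength of the interaction between the atoms can be tuned in the laboratory. If the attraction is made too strong, the condensate collapses \cite{Don}. In planar gases the threshold for collapse is marked by the Townes soliton, which was observed in \cite{CHu}.

The mathematical theory of these phenomena rests on the Gross--Pitaevskii (GP) model. In a frame rotating at the velocity $\Omega\in\R$, one atom is described by
\begin{equation*}
 h:=(-i\nabla-\Omega x^\perp)^2+W(x)\ \ \hbox{in}\ \ L^2(\R^2),\qquad 0\le W\in L^\infty_{loc}(\R^2),
\end{equation*}
where $x^\perp=(-x_2,x_1)$, and $W$ is the trap corrected by the centrifugal potential. A condensate with attraction strength $a>0$ evolves by
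\begin{equation}\label{GP}
 i\partial_tu=hu-a|u|^2u,\qquad \|u(t)\|_2=1,
\end{equation}
and its ground states are the minimizers of
\begin{equation}\label{Ia}
 I(a):=\inf_{\|u\|_2=1}F_a(u),\qquad F_a(u):=\la u,hu\ra-\frac a2\int_{\R^2}|u|^4dx .
\end{equation}
Our guiding example is the anharmonic trap of Guo, Li and Luo \cite{GLL}, for which
\begin{equation}\label{trap}
 W(x)=\frac{\Omega^2}{8}\big(|x|^2-1\big)^2,\qquad\Omega>0 .
\end{equation}
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q-Q^3=0$ in $\R^2$, and set $a^*:=\|Q\|_2^2$. The role of $a^*$ was identified in \cite{We,GS}, and under rotation one has the following.

\vskip 0.05truein
\noindent\textbf{Theorem A (\cite[Theorem 1.1]{GLY}).}
For the trap \eqref{trap}, $I(a)$ has a minimizer if and only if $a<a^*$.
\vskip 0.05truein

\noindent It was shown in \cite{GLL} that, as $a\nearrow a^*$, these minimizers concentrate at a point of the unit circle and have no vortex in a large disc. The limit of fast rotation is studied in \cite{CGL}. For $a>a^*$ one has $I(a)=-\infty$, and solutions of \eqref{GP} may blow up in finite time \cite{Gl}.

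All these results concern the GP model, and one would like to know that the gas itself obeys it. The gas is described by the Hamiltonian
\begin{equation}\label{HN}
 H_N:=H_0-g_N\sum_{1\le i<j\le N}v^{\eps_N}(x_i-x_j),\qquad H_0:=\sum_{j=1}^Nh_j,\qquad v^\eps(x):=\eps^{-2}v(x/\eps),
\end{equation}
acting on the symmetric functions in $L^2(\R^{2N})$. Throughout the paper, $v$ is real, bounded, radial and supported in the unit disc, $\int v=1$, and $g_N>0$. Our only assumption on the parameters is
\begin{equation}\label{scal}
 \eps_N\to0\quad\hbox{and}\quad \frac1N\Big(\frac1{g_N}-\frac1{4\pi}\log\frac1{\eps_N}\Big)\to\frac1a\in(0,\infty)\quad\hbox{as}\ \ N\to\infty .
\end{equation}
In physical terms, the scattering length is $e^{4\pi N/a+o(N)}$. Condition \eqref{scal} contains three regimes.
\begin{enumerate}
\item If $\log(1/\eps_N)=o(N)$, for instance $\eps_N=N^{-\beta}$, then $Ng_N\to a$. The coupling in \eqref{GP} is given by first order perturbation theory.
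\item If $\eps_N=e^{-cN}$ and $g_N=b/N$, then $1/a=1/b-c/(4\pi)$. This is the GP regime, where short-range correlations change the coupling at leading order.
\item If $\log(1/\eps_N)\gg N$, then $Ng_N\to0$, and the nonlinearity comes from the correlations alone. This is the zero-range regime.
\end{enumerate}

For repulsive gases the GP regime is well understood. We refer to \cite{LSY,LS} for ground states, and to \cite{ESY,JLP} for the dynamics. For attractive planar gases, the derivations known to us are confined to the first regime. Problem \eqref{Ia} was obtained for bounded ranges of $\beta$ in \cite{LNR2,LNR3,NR}, and Junge and Visconti \cite{JV} reached all $\beta$, as well as exponential scalings short of the GP regime. Equation \eqref{GP} was derived by Chen and Holmer \cite{CHo} for $\beta<1/6$, by Nam and Napi\'orkowski \cite{NN} for $\beta<1$, and by Jeblick and Pickl \cite{JP} for all $\beta$ under the stability hypothesis $H_N\ge-CN$; see also the recent preprint \cite{Re}. Stability fails for $a>a^*$. In that case Bo{\ss}mann, Dietze and Nam \cite{BDN} treated $\beta<3/2$. At the other end, for zero-range forces without a trap, Frank and Seiringer \cite{FS} recently proved the exponential growth rate of the binding energy predicted by Hammer and Son \cite{HS}; see also \cite{LW}. In the present scaling, their theorem shows that for $a>a^*$ the spectrum extends down to $-e^{cN}$ for some $c>0$.

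The main result of this paper is that \eqref{GP} is valid in all three regimes and for every $a>0$. We write $\gamma^{(k)}_\Psi$ for the $k$-particle density matrix of a normalized symmetric $\Psi$, with trace one, and $\|\cdot\|_{\rm tr}$ for the trace norm.

\begin{thm}\label{th1}
Assume \eqref{scal} for some $a>0$, and let $u\in C([0,T];D(h))\cap C^1([0,T];L^2)$ solve \eqref{GP}. Let $\Psi_{N,0}$ be normalized symmetric functions such that
\begin{equation}\label{init}
 \la u(0),\gamma^{(1)}_{\Psi_{N,0}}u(0)\ra\to1\quad\hbox{and}\quad
 \lim_{E\to\infty}\limsup_{N\to\infty}\big\|\one(H_0>EN)\Psi_{N,0}\big\|=0 .
\end{equation}
Then $\Psi_N(t):=e^{-itH_N}\Psi_{N,0}$ satisfies, for every $k\ge1$,
\begin{equation*}
 \sup_{0\le t\le T}\Big\|\gamma^{(k)}_{\Psi_N(t)}-|u(t)^{\otimes k}\ra\la u(t)^{\otimes k}|\Big\|_{\rm tr}\to0\ \ \hbox{as}\ \ N\to\infty .
\end{equation*}
\end{thm}

\noindent Here $T$ is any time before the solution ceases to exist in $D(h)$. Thus the gas follows a collapsing solution arbitrarily close to the collapse, and it follows a global solution for all times. The potential $v$ may change sign, and no stability of $H_N$ is required. The second condition in \eqref{init} holds whenever $\la\Psi_{N,0},H_0\Psi_{N,0}\ra\le CN$. In particular, the uncorrelated state $u(0)^{\otimes N}$ is allowed. Unlike \cite{NN,BDN}, we give no rate of convergence and do not describe the fluctuations.

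Since $\eps_N$ may vanish arbitrarily fast, the theorem passes to point interactions. Let $h=-\Delta$, let $v$ be the convolution square of a radial mollifier, and take $g=\frac{4\pi}{L}(1-\frac{4\pi N}{aL})$ with $L=\log(1/\eps)$. For fixed $N$ and $\eps\to0$, the operators \eqref{HN} converge in the norm resolvent sense \cite{GQT} to the Hamiltonian $H_N^\delta$ of the two-dimensional delta-Bose gas, cf. \cite{DFT,DR}. Hence $e^{-itH_N}\Psi_{N,0}\to e^{-itH_N^\delta}\Psi_{N,0}$ uniformly on $[0,T]$. Also $g^{-1}-L/(4\pi)\to N/a$. Choosing $\eps_N$ small enough for each $N$, we obtain the following.

\begin{cor}\label{cor}
For $h=-\Delta$ and every $a>0$, Theorem \ref{th1} holds with $H_N^\delta$ in place of $H_N$.
\end{cor}

\noindent To our knowledge, the time-dependent cubic Schr\"odinger equation had been derived from point interactions only in one dimension.

\subsection{Proof strategy of Theorem \ref{th1}}

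In the zero-range regime the kinetic and the interaction energies may be much larger than $N$, and they almost cancel. We therefore do not estimate them separately. As in the theory of point interactions \cite{DFT,DR}, we attach to $\Psi$ its \emph{charge} $\xi$, which is essentially $Ng_N|v^{\eps_N}(x_1-x_2)|^{1/2}\Psi$, and we study the linear equation that $\xi$ satisfies.

The first step is to show that the coupling between different pairs in this equation has norm $O(N)$. When $v\ge0$ the bound holds with the constant $1/a^*$, and this settles the question for ground states. Let $E_N$ be the bottom of the spectrum of $H_N$, and let $\mathcal S_a$ be the set of minimizers of $I(a)$.

\begin{thm}\label{th2}
Assume \eqref{scal}, $v\ge0$, and $W(x)\to\infty$ as $|x|\to\infty$.
\begin{enumerate}
\item If $a>a^*$, then $E_N/N\to-\infty$.
\item If $a<a^*$, then $E_N/N\to I(a)$. Moreover, normalized ground states $\Psi_N$ of $H_N$ satisfy, for every $k\ge1$,
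\begin{equation}\label{BEC}
 \inf_{\mu}\Big\|\gamma^{(k)}_{\Psi_N}-\int_{\mathcal S_a}|u^{\otimes k}\ra\la u^{\otimes k}|\,d\mu(u)\Big\|_{\rm tr}\to0\ \ \hbox{as}\ \ N\to\infty,
\end{equation}
where $\mu$ runs over the probability measures on $\mathcal S_a$.
\end{enumerate}
\end{thm}

\noindent For purely attractive potentials, this carries the result of \cite{JV} to the GP regime and beyond. For the trap \eqref{trap}, it shows that the minimizers analyzed in \cite{GLL} are the condensates of the true ground state. Without trap and at zero range, the sharp bound behind Theorem \ref{th2} amounts to the energy lower bound of \cite{FS}, and we claim no novelty for it in that case.

The second step is the main one, and replaces stability. For $a>a^*$ the conservation of $\la\Psi,H_N\Psi\ra$ is of no use, because an exponentially small part of $\Psi$ can carry a huge negative energy. The bound $\|H_N\Psi\|\le KN$ is conserved as well (the second moment of the energy also appears in \cite{JP}). We prove that it controls the part of $\xi$ in which only a small fraction of the particles has high energy. The rest of $\xi$ is only bounded by $e^{CN}$. However, it takes a number of collisions proportional to $N$ to pass from one part to the other, and each of them costs a factor which is small for large $K$.

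In the last step we count the number $\cN$ of particles outside the condensate, as in the method of Pickl \cite{Pi,KP}. The estimates of the second step do not close a Gronwall inequality for $\cN$. They do bound the rate of change of $\log\cN$ on the scale $\cN\sim N$, and this is enough. Logarithmic weights are used in a similar way in \cite{CDL}, and cutoffs of $\cN$ on many scales in \cite{BDN}.

Section 2 contains the basic estimates of the interaction, and Section 3 the proof of Theorem \ref{th2}. The estimates without stability are established in Section 4, and Theorem \ref{th1} is proved in Section 5. Sections 4 and 5 do not depend on Section 3.

\section{Basic Estimates of the Interaction}

In this section we collect the two-body and many-body inequalities used later. Adding a constant to $W$ only changes phases and shifts energies, so we assume from now on that $W\ge1$. We write $g=g_N$, $\eps=\eps_N$, and take $N$ large. Constants $c,C>0$ are independent of $N$. For a function $w$ on $\R^2$, $w_{ij}$ denotes multiplication by $w(x_i-x_j)$.

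Let $k_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$. The diamagnetic inequality \cite{AHS} states that $|e^{-th}\varphi|\le e^{-t}k_t*|\varphi|$. Hence $e^{-th}$ maps $L^2$ to $L^\infty$ with norm at most $Ct^{-1/2}$, $h^{-1}$ maps $L^2$ to $L^\infty$, and by the Sobolev inequality $h^{-1/4}$ maps $L^2$ to $L^4$. Freezing the other variables, we get
\begin{equation}\label{one}
 \|w_{12}e^{-th_1}\|\le Ct^{-1/2}\|w\|_2,\quad \|w_{12}h_1^{-1}\|\le C\|w\|_2,\quad \|w_{12}h_1^{-1/4}\|\le C\|w\|_4 .
\end{equation}
Since $\one(\min(h_1,h_2)\le E)=\one(h_1\le E)+\one(h_2\le E)\one(h_1>E)$, the first bound gives
\begin{equation}\label{min}
 \|w_{12}\one(\min(h_1,h_2)\le E)\|\le C\sqrt E\,\|w\|_2 .
\end{equation}
The sharp Gagliardo--Nirenberg inequality \cite{We}, applied to $|u|$, gives
\begin{equation}\label{GN}
 F_b(u)\ge(1-b/a^*)\la u,hu\ra\quad\hbox{for}\ \ \|u\|_2=1,\ \ 0<b\le a^* .
\end{equation}

In the next two lemmas $\psi$ is symmetric in $x_1,\dots,x_n$, where $n\ge2$, and may depend on further variables. We put $\bar h=\frac1n\sum_{j\le n}h_j$. The first lemma is a scale invariant form of the second moment method of \cite{LNR3}.

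\begin{lem}\label{lem1}
Let $\|w\|_2\le1$, $\mu>0$, and let $\chi$ be a function of $h_1,\dots,h_n$ with $|\chi|\le1$. Then we have
\begin{enumerate}
\item $\|w_{12}\chi\psi\|^2\le C\mu\big\la\psi,\big[(\bar h/\mu)^{3/4}+(\bar h/\mu)^{5/4}\big]\psi\big\ra$.
\item Suppose that $\chi=0$ unless $h_1,h_2>R$, and that on $\psi$ at most $\delta n$ of the $h_j$ exceed $R$, where $\delta\le1$. Then (1) holds with an additional factor $\delta^{3/4}$.
\item Suppose that $|\chi|\le s(h_1+h_2)$. Then
\[
 \|w_{12}\chi\psi\|^2\le C\mu(s\mu)^{3/4}\big\la\psi,\big[(\bar h/\mu)^{3/2}+(\bar h/\mu)^{2}\big]\psi\big\ra .
\]
Also $\|w_{12}\chi\psi\|^2\le Cs^{3/4}\la\psi,h_1h_2\psi\ra$, even if $\psi$ is not symmetric.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof.}
Let $m=\min(h_1,h_2)$. By \eqref{min},
$\|w_{12}\varphi\|\le C\sum_{j\in\mathbb Z}(2^j\mu)^{1/2}\|\one(2^{j-1}\mu<m\le2^j\mu)\varphi\|$.
The Cauchy--Schwarz inequality with the weights $2^{|j|/4}$ yields
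\begin{equation}\label{dyad}
 \|w_{12}\chi\psi\|^2\le C\big\la\psi,|\chi|^2\big(\mu^{1/4}m^{3/4}+\mu^{-1/4}m^{5/4}\big)\psi\big\ra .
\end{equation}
For $0<\alpha\le1$, averaging over pairs and concavity give
\begin{equation}\label{avg}
 \la\psi,h_1^\alpha h_2^\alpha\psi\ra\le2\Big\la\psi,\Big(\frac1n\sum_jh_j^\alpha\Big)^2\psi\Big\ra\le2\la\psi,\bar h^{2\alpha}\psi\ra .
\end{equation}
Since $m\le(h_1h_2)^{1/2}$, we obtain (1) with $\alpha=3/8$ and $\alpha=5/8$. In the case (2) the sum in \eqref{avg} may be restricted to $h_j>R$, and H\"older's inequality gives the factor $\delta^{2-2\alpha}\le\delta^{3/4}$. In the case (3) we have $|\chi|^2\le(2s\max(h_1,h_2))^{3/4}$. The operator in \eqref{dyad} is then at most $Cs^{3/4}[\mu^{1/4}(h_1h_2)^{3/4}+\mu^{-1/4}h_1h_2]$. We apply \eqref{avg} for the first bound, and take $\mu=1$ for the second.
\qed
\vskip 0.05truein

The second lemma is a many-body Gagliardo--Nirenberg inequality. The idea of treating the other particles as fixed sources goes back to L\'evy-Leblond \cite{LL}.

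\begin{lem}\label{lem2}
Let $\nu\ge0$ satisfy $\int\nu=1$, and let $s>0$ and $0<b\le a^*$. Then
\begin{equation*}
 \big\|\nu_{12}^{1/2}e^{-s(h_1+h_2)}\psi\big\|^2\le\la\psi,(\nu*k_{2s})_{12}\psi\ra\le\frac2b\big\la\psi,(h_1-I(b))\psi\big\ra+\frac{\|\psi\|^2}{8\pi s(n-1)} .
\end{equation*}
\end{lem}

\noindent\textbf{Proof.}
The first bound follows from the diamagnetic and Jensen inequalities. Let $\|\psi\|=1$, let $Y$ collect all variables except $x_1$, and let $\mathbb E$ be the expectation for the density $\|\psi(\cdot,Y)\|_2^2$. Put
\[
 u_Y=\frac{\psi(\cdot,Y)}{\|\psi(\cdot,Y)\|_2},\quad \rho_Y=\frac1{n-1}\sum_{j=2}^nk_s(\cdot-x_j),\quad \alpha=\mathbb E\|u_Y\|_4^4,\quad\beta=\mathbb E\|\rho_Y\|_2^2<\infty .
\]
By symmetry and Young's inequality,
\[
 \la\psi,(\nu*k_{2s})_{12}\psi\ra=\mathbb E\int|u_Y|^2\,(\nu*k_s*\rho_Y)\,dx\le\frac{\alpha+\beta}2 .
\]
The same bound holds for $\la\psi,(k_{2s})_{12}\psi\ra$. Expanding the square in $\beta$ and using symmetry again, we find
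\[
 \beta\le\frac{k_{2s}(0)}{n-1}+\la\psi,(k_{2s})_{12}\psi\ra\le\frac1{8\pi s(n-1)}+\frac{\alpha+\beta}2 .
\]
Hence $\frac12(\alpha+\beta)\le\alpha+\frac1{8\pi s(n-1)}$. Finally, $F_b(u_Y)\ge I(b)$ and $\mathbb E\la u_Y,hu_Y\ra=\la\psi,h_1\psi\ra$, which bounds $\alpha$.
\qed
\vskip 0.05truein

We turn to a single pair. Set $A_{ij}=|v^\eps_{ij}|^{1/2}$, $A=A_{12}$ and $J=\operatorname{sgn}v^\eps_{12}$, with $\operatorname{sgn}0=1$. For $\lambda\ge1$ put
\begin{equation*}
 G_\lambda=(H_0+\lambda)^{-1},\qquad\kappa(\lambda)=\frac1g-\frac1{8\pi}\log_+\frac1{\lambda\eps^2}.
\end{equation*}
By \eqref{scal}, $g^{-1}\ge\kappa(\lambda)\ge\kappa(1)=N/a+o(N)$. We shall also use the length $\ell:=\max\{\eps,N^{-20}\}$, for which
\begin{equation}\label{kl}
 \kappa_\ell:=\frac1g-\frac1{4\pi}\log\frac\ell\eps=\kappa(1)+O(\log N)=\frac Na+o(N).
\end{equation}

\begin{lem}\label{lem3}
For all $\lambda\ge1$ and $\xi\in L^2(\R^{2N})$,
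\begin{equation}\label{inv}
 \|\xi\|\le\frac C{\kappa(\lambda)}\big\|(g^{-1}J-AG_\lambda A)\xi\big\| .
\end{equation}
If $v\ge0$, then in addition $AG_1A\le\frac1{4\pi}\log\frac1\eps+C$.
\end{lem}

\noindent\textbf{Proof.}
Write $\kappa=\kappa(\lambda)=g^{-1}-\Lambda$. For a real $\varphi\in H^1(\R^2)$, let $m(r)$ be its mean over the circle $|x|=r$, and put
\[
 m=m(\eps),\qquad d^2=\int_{|x|<\eps}|\nabla\varphi|^2,\qquad \mathcal Q=\int_{|x|>\eps}\big(2|\nabla\varphi|^2+\lambda\varphi^2\big).
\]
For $r=\max\{\eps,\lambda^{-1/2}\}$, the Cauchy--Schwarz and trace inequalities give
\[
 |m-m(r)|^2\le\Lambda\int_{\eps<|x|<r}2|\nabla\varphi|^2,\qquad m(r)^2\le C\int_{r<|x|<2r}\big(|\nabla\varphi|^2+\lambda\varphi^2\big).
\]
Therefore $m^2\le(\Lambda+C)\mathcal Q$. By the Poincar\'e inequality, $\int|v^\eps|\,|\varphi-m|^2\le Cd^2$. As $g\to0$, it follows that
\[
 g\int v^\eps\varphi^2\le gm^2+Cg|m|d+Cg d^2\le(g+Cg^2)m^2+d^2 .
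\]
Since $(\Lambda+C)^{-1}-g\ge g^2(\kappa-C)$ and $\kappa g^2\le1$, we conclude that
\[
 \int\big(2|\nabla\varphi|^2+\lambda\varphi^2-gv^\eps\varphi^2\big)\ge d^2+\frac12\kappa g^2m^2\ge c\kappa g^2\int|v^\eps|\varphi^2 .
\]
We apply this to the modulus of an $N$-body function, in the variable $x_1-x_2$. The diamagnetic inequality then gives
\begin{equation}\label{two}
 H_0+\lambda-gv^\eps_{12}\ge c\kappa g^2A^2 .
\end{equation}
Now let $\zeta=(g^{-1}J-AG_\lambda A)\xi$ and $\Phi=G_\lambda A\xi$. Then $\xi=gJ(A\Phi+\zeta)$, so that $(H_0+\lambda-gv^\eps_{12})\Phi=gAJ\zeta$. By \eqref{two}, $g\|A\Phi\|\le C\kappa^{-1}\|\zeta\|$, and \eqref{inv} follows.

If $v\ge0$, then $\int v^\eps\varphi^2\le(|m|+Cd)^2\le(\Lambda+C)(\mathcal Q+d^2)$. Thus $A^2\le(\Lambda+C)(H_0+\lambda)$, and we take $\lambda=1$.
\qed

\subsection{The equation of the charge}

From now on $n=N-2$ and $H'=\sum_{j\ge3}h_j$. Let $\mathcal K\subset L^2(\R^{2N})$ consist of the functions which are symmetric in $x_1,x_2$ and in $x_3,\dots,x_N$. For $\xi\in\mathcal K$ and a pair $\tau=\{i,j\}$, let $\xi_\tau$ be the copy of $\xi$ in which $x_i,x_j$ take the place of $x_1,x_2$. We define a map $\cT$ from symmetric functions to $\mathcal K$, and its adjoint, by
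\[
 \cT\Psi=\binom N2^{1/2}A\Psi,\qquad \cT^*\xi=\binom N2^{-1/2}\sum_\tau A_\tau\xi_\tau .
\]
The \emph{charge} of a symmetric $\Psi\in D(H_0)$ is $\xi:=gJ\cT\Psi$. With this definition,
\begin{equation}\label{rep}
 H_N\Psi=H_0\Psi-\cT^*\xi,\qquad \Psi=G_\lambda(H_N+\lambda)\Psi+G_\lambda\cT^*\xi .
\end{equation}
For $\zeta,\xi\in\mathcal K$ we have $\la\zeta,\cT e^{-tH_0}\cT^*\xi\ra=\sum_\tau\la A\zeta,e^{-tH_0}A_\tau\xi_\tau\ra$. We accordingly write
\begin{equation}\label{DXY}
 \cT e^{-tH_0}\cT^*=D_t+X_t+Y_t ,
\end{equation}
where $D_t$, $X_t$ and $Y_t$ collect the pairs $\tau$ having two, one and no index in common with $\{1,2\}$. Put
\begin{gather*}
 \xi^t=e^{-tH'/2}\xi,\qquad L_t\xi=\binom n2^{1/2}A_{34}e^{-t(h_3+h_4)/2}\xi^t,\\
 \cR_t(\xi)=\frac1t\big\la\xi^t,\big[(tH')^{1/2}+(tH')^2\big]\xi^t\big\ra .
\end{gather*}
By the spectral theorem, $\int_0^\infty\cR_t(\xi)dt\le C\|\xi\|^2$. Let $S$ exchange $(x_1,x_2)$ with $(x_3,x_4)$.

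\begin{prop}\label{prop1}
For $\zeta,\xi\in\mathcal K$ and $t>0$, we have
\begin{enumerate}
\item $0\le D_t\le Ct^{-1}e^{-tH'}$.
\item $|\la\zeta,X_t\xi\ra|\le C\sqrt N\,\cR_t(\zeta)^{1/2}\cR_t(\xi)^{1/2}$.
\item $\la\zeta,Y_t\xi\ra=\la L_t\zeta,SL_t\xi\ra$ and $\|L_t\xi\|^2\le CN\cR_t(\xi)$.
\end{enumerate}
Consequently,
\begin{equation}\label{off}
 \int_0^\infty|\la\zeta,(X_t+Y_t)\xi\ra|dt\le CN\|\zeta\|\|\xi\|,\qquad\|G_\lambda\cT^*\|^2\le CN/\lambda .
\end{equation}
\end{prop}

\noindent\textbf{Proof.}
1. This follows from $D_t=Ae^{-t(h_1+h_2)}Ae^{-tH'}$ and \eqref{one}.

2. Let $H''=\sum_{j\ge4}h_j$. Since $h_3$ commutes with $A_{12}$ and $h_2$ commutes with $A_{13}$,
\[
 \la\zeta,X_t\xi\ra=2n\big\la e^{-th_3-tH''/2}\zeta,\ A_{12}e^{-th_1}A_{13}\,e^{-th_2-tH''/2}\xi_{13}\big\ra .
\]
For fixed $x_2,x_3$, the operator $A_{12}e^{-th_1}A_{13}$ in the variable $x_1$ has Hilbert--Schmidt norm at most $\beta_t(x_2-x_3)$, where $\beta_t^2=|v^\eps|*|v^\eps|*k_t^2$. Note that $\|\beta_t^{1/2}\|_4^2=\|\beta_t\|_2\le Ct^{-1/2}$. We put one factor $\beta_t^{1/2}$ on each side, and use the last bound of \eqref{one}, in $x_3$ on the left and in $x_2$ on the right. This gives
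\[
 |\la\zeta,X_t\xi\ra|\le Cnt^{-1/2}\|h_3^{1/4}\zeta^t\|\,\|h_3^{1/4}\xi^t\| .
\]
By symmetry and concavity, $\|h_3^{1/4}\xi^t\|^2\le\la\xi^t,(H'/n)^{1/2}\xi^t\ra$, which proves (2).

3. The identity holds because $A_{12}$ commutes with $h_3,h_4$ and $A_{34}$ commutes with $h_1,h_2$. The bound is Lemma \ref{lem1} (1) in the variables $x_3,\dots,x_N$, with $\mu=1/(nt)$, so that $\bar h/\mu=tH'$.

The first estimate of \eqref{off} is now immediate. For the second, we write $\cT G_\lambda^2\cT^*=\int_0^\infty te^{-\lambda t}(D_t+X_t+Y_t)dt$, and use $\|tD_t\|\le C$ and $te^{-\lambda t}\le1/\lambda$.
\qed
\vskip 0.05truein

We record a consequence. Suppose that a symmetric $\Psi\in D(H_0)$ satisfies, for some $K\ge1$,
\begin{equation}\label{K}
 \|\Psi\|\le1,\qquad\|H_N\Psi\|\le KN .
\end{equation}
Then
\begin{equation}\label{tail}
 \|\one(H_0>E)\Psi\|\le C\sqrt{N/E}\,\big(\sqrt K+\|\xi\|\big)\quad\hbox{for all}\ \ E>0 .
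\end{equation}
Indeed, this is trivial for $E\le KN$. Otherwise we use \eqref{rep} with $\lambda=KN$, the inequality $\one(H_0>E)G_\lambda\le2G_E$, and \eqref{off}.

\section{Limiting Behavior of Ground States as $N\to\infty$}

In this section we prove Theorem \ref{th2}, so that $v\ge0$ and $J=1$. We begin with the upper bound.

\begin{lem}\label{lem4}
For every $a>0$, $\limsup_{N\to\infty}E_N/N\le I(a)$.
\end{lem}

\noindent\textbf{Proof.}
Fix a normalized $u\in C_c^\infty(\R^2)$, and put
\[
 \varphi=u^{\otimes N},\qquad f(x)=\frac1{4\pi\kappa_\ell}\log_+\frac{\ell}{\max\{|x|,\eps\}},\qquad\mathcal F=1+\sum_{i<j}f_{ij}.
\]
Either $f=0$ or $\ell=N^{-20}$, and hence $\|f\|_2+\|f\|_4^2+\|\nabla f\|_1\le CN^{-20}$. It follows that $\|(\mathcal F^2-1)\varphi\|\le CN^{-16}$. Thus $\|\mathcal F\varphi\|\to1$, and
\begin{align*}
 \la\mathcal F\varphi,H_0\mathcal F\varphi\ra&=\operatorname{Re}\la\mathcal F^2\varphi,H_0\varphi\ra+\int|\nabla\mathcal F|^2|\varphi|^2\\
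 &=N\la u,hu\ra+\binom N2\int2|\nabla f|^2\rho\,dx+o(1),
\end{align*}
where $\rho(x)=\int|u(x+y)|^2|u(y)|^2dy$. Here the cross terms of $|\nabla\mathcal F|^2$ were bounded by $CN^3\|\nabla f\|_1^2$. On the support of $v^\eps_{ij}$ we have $\mathcal F\ge1+f_{ij}=(g\kappa_\ell)^{-1}$. Moreover, $\int2|\nabla f|^2=(g^{-1}-\kappa_\ell)\kappa_\ell^{-2}$ and $|\rho(x)-\rho(0)|\le C|x|$. Hence
\[
 \int\Big(2|\nabla f|^2-\frac{v^\eps}{g\kappa_\ell^2}\Big)\rho\,dx=-\frac{\|u\|_4^4}{\kappa_\ell}+O\Big(\frac{\ell+\eps/g}{\kappa_\ell^2}\Big).
\]
By \eqref{scal}, $\eps/g=o(N)$. In view of \eqref{kl}, we get $E_N\le NF_a(u)+o(N)$. The lemma follows because $C_c^\infty$ is a form core of $h$.
\qed
\vskip 0.05truein

We next determine the constant in Proposition \ref{prop1} (3).

\begin{lem}\label{lem5}
For $0<b\le a^*$, $t>0$ and $\xi\in\mathcal K$,
\[
 \|L_t\xi\|^2\le\frac Nb\big\la\xi^t,(H'-nI(b))\xi^t\big\ra+CN^{31/32}\cR_t(\xi).
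\]
\end{lem}

\noindent\textbf{Proof.}
Let $s=\sqrt n\,t$ and $\xi_+=\one(tH'>n^{-1/4})\xi$. We write $L_t\xi=\alpha_1+\alpha_2+\alpha_3$, where
\[
 \alpha_1=L_t(\xi-\xi_+),\qquad\alpha_3=\binom n2^{1/2}A_{34}e^{-s(h_3+h_4)}\xi_+^t .
\]
We use Lemma \ref{lem1} with $\mu=1/(nt)$. Part (1) gives $\|\alpha_1\|^2\le CN^{15/16}\cR_t(\xi)$. Part (3), with $\chi=e^{-t(h_3+h_4)/2}-e^{-s(h_3+h_4)}$, gives $\|\alpha_2\|^2\le CN^{5/8}\cR_t(\xi)$. By Lemma \ref{lem2} and $H'\ge nI(b)$,
\[
 \|\alpha_3\|^2\le\frac Nb\big\la\xi^t,(H'-nI(b))\xi^t\big\ra+\frac ns\|\xi_+^t\|^2 .
\]
The last term is at most $n^{5/8}\cR_t(\xi)$, since $1\le n^{1/8}(tH')^{1/2}$ on $\xi_+$. We conclude by Proposition \ref{prop1} (3) and $\|L_t\xi\|^2\le\|\alpha_3\|^2+2\|L_t\xi\|\|\alpha_1+\alpha_2\|$.
\qed
\vskip 0.05truein

\noindent\textbf{Proof of Theorem \ref{th2}.}
For $a>a^*$ we have $I(a)=-\infty$ by scaling, and Lemma \ref{lem4} applies. Let $a<a^*$, and let $\Psi$ be a normalized ground state with charge $\xi$.

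\emph{Step 1.} The operator $h$ has compact resolvent, and its lowest eigenvalue is strictly larger than $I(a)$. By Lemma \ref{lem4}, $H'-E_N\ge cH'\ge cn$ for large $N$. Hence $\Psi=(H_0-E_N)^{-1}\cT^*\xi$, $\xi\ne0$, and $\int_0^\infty e^{tE_N}\cR_t(\xi)dt\le C\|\xi\|^2$. Define
\[
 \Sigma_\eta=\int_\eta^\infty\cT e^{-t(H_0-E_N)}\cT^*dt,\qquad y(t_1,t_2)=\frac1{N\|\xi\|^2}\int_{t_1}^{t_2}e^{tE_N}\|L_t\xi\|^2dt ,
\]
so that $\Sigma_0\xi=g^{-1}\xi$. For $t\le1/N$ we have $e^{tE_N}\le e^{-t}+CNt$, and for $t\ge1/N$ we have $e^{tE_N}D_t\le Ct^{-1}e^{-cNt}$. Thus, by Lemma \ref{lem3},
\[
 \int_0^\infty e^{tE_N}D_tdt\le AG_1A+C\le\frac1{4\pi}\log\frac1\eps+C .
\]
Together with \eqref{scal} and Proposition \ref{prop1}, this gives
\begin{equation}\label{Sig}
 \frac{\la\xi,\Sigma_\eta\xi\ra}{N\|\xi\|^2}\ge\frac1a-y(0,\eta)-o(1)\quad\hbox{uniformly in}\ \ 0<\eta\le\infty .
\end{equation}
In particular, $y(0,\infty)\ge1/a-o(1)$.

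\emph{Step 2.} Let $a<b<a^*$. If $E_N\le nI(b)$ along a subsequence, then integrating Lemma \ref{lem5} gives $y(0,\infty)\le1/b+o(1)$, which contradicts Step 1. The function $I$ is concave, and hence continuous on $(0,a^*)$. Letting $b\searrow a$, we obtain $E_N/N\to I(a)$.

We apply this result to the coupling $g'$ given by $1/g'=1/g-c_1N$, where $c_1=\frac12(1/a-1/a^*)$. By \eqref{GN}, the corresponding Hamiltonian is non-negative for large $N$. Since $g'-g\ge c_1Ng^2$, its expectation in $\Psi$ is at most $E_N-c_1N\|\xi\|^2$. Therefore $\|\xi\|\le C$, and \eqref{tail} yields
\begin{equation}\label{gstail}
 \|\one(H_0>EN)\Psi\|^2\le C/E .
\end{equation}

\emph{Step 3.} Fix a small $\eta_0>0$, and put $\eta=\eta_0/N$ and $P=1-\la\xi,e^{-\eta(H'-E_N)}\xi\ra/\|\xi\|^2$. On $(0,\eta)$ we use Lemma \ref{lem5} with $b=a^*$ and $H'-nI(a^*)\le H'-E_N+CN$. On $(\eta,\infty)$ we use it with $b=a$ and $H'-nI(a)\le(1+o(1))(H'-E_N)$. We obtain
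\[
 y(0,\eta)\le\frac P{a^*}+C\eta_0+o(1),\qquad y(\eta,\infty)\le\frac{1-P}a+o(1).
\]
The sum is at least $1/a-o(1)$, and $a<a^*$. Hence $P$ and $y(0,\eta)$ are at most $C\eta_0+o(1)$. By \eqref{Sig}, for large $N$,
\begin{equation}\label{Sig2}
 \la\xi,\Sigma_\eta\xi\ra\ge\frac Nb\|\xi\|^2,\qquad\hbox{where}\ \ b:=a+C\eta_0<a^* .
\end{equation}

\emph{Step 4.} Let $\varphi=e^{-\eta(H_0-E_N)}\Psi$ and $\psi=\varphi/\|\varphi\|$. By \eqref{gstail}, $\limsup_N\|\psi-\Psi\|$ tends to zero with $\eta_0$. Since $\cT\varphi=\Sigma_\eta\xi$, \eqref{Sig2} gives
\[
 \la\varphi,(H_0-E_N)\varphi\ra=\la\xi,\Sigma_{2\eta}\xi\ra\le\la\xi,\Sigma_\eta\xi\ra\le\frac bN\frac{\la\xi,\Sigma_\eta\xi\ra^2}{\|\xi\|^2}\le\frac bN\|\cT\varphi\|^2 .
\]
It follows that
\begin{equation}\label{mf}
 \la\psi,h_1\psi\ra-\frac b2\|A\psi\|^2\le\frac{E_N}N .
\end{equation}
Moreover, $\|H_0\psi\|\le CN/\eta_0$. As $h$ has compact resolvent, the quantum de Finetti theorem \cite{LNR1} applies. It states that any subsequence has a further subsequence along which $\gamma_\psi^{(k)}\to\int|u^{\otimes k}\ra\la u^{\otimes k}|d\mu(u)$ in trace norm for all $k$, where $\mu$ is a probability measure on the unit sphere of $L^2$. For fixed $s>0$, Lemma \ref{lem1} (3) and the first bound of Lemma \ref{lem2} give
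\[
 \|A\psi\|\le\la\psi,(v^\eps*k_{2s})_{12}\psi\ra^{1/2}+Cs^{3/8}/\eta_0 .
\]
Since $v^\eps*k_{2s}\to k_{2s}$ uniformly, letting $N\to\infty$ and then $s\to0$ shows that $\limsup\|A\psi\|^2\le\int\|u\|_4^4d\mu$. By \eqref{mf} and Fatou's lemma, $\int F_b\,d\mu\le I(a)$. It then follows from \eqref{GN} that
\[
 \int\big(F_a(u)-I(a)\big)d\mu(u)\le C\eta_0 .
\]
By \eqref{GN} again, minimizing sequences of $I(a)$ are precompact in $L^2\cap L^4$, and their limit points lie in the compact set $\mathcal S_a$. Hence $\int\operatorname{dist}(u,\mathcal S_a)d\mu$ is bounded by a quantity which tends to zero with $\eta_0$. Pushing $\mu$ forward to $\mathcal S_a$ by a measurable nearest point map, and letting $\eta_0\to0$, we obtain \eqref{BEC}.
\qed

\section{Refined Estimates without Stability}

We return to a general $v$ and an arbitrary $a>0$. For $R\ge1$, the particles of high energy are counted by
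\[
 \cM=\sum_{j=1}^N\one(h_j>R),\qquad\cM'=\sum_{j=3}^N\one(h_j>R).
\]
The following proposition is the key to Theorem \ref{th1}.

\begin{prop}\label{prop2}
There exist $\delta\in(0,\frac1{10})$ and $C_0,C\ge1$, independent of $R$ and $K$, with the following property. Let $R\ge1$, $K\ge K_0(R)$ and $N\ge N_0(R,K)$, and let $\Psi$ satisfy \eqref{K}. Then we have
\begin{enumerate}
\item $\|\xi\|+\|H_0^{1/4}\Psi\|\le e^{C_0N}$.
\item $\|\one(\cM'\le4\delta N)\xi\|\le C\sqrt K$.
\item The symmetric functions
\begin{equation}\label{Th}
 \Theta:=\one(\cM\le4\delta N)\Psi,\qquad\psi:=\one(H_0\le N^{9/8})\Theta
\end{equation}
satisfy, for all $E>0$,
\begin{equation}\label{reg}
 \|\one(H_0>E)\Theta\|^2\le\frac{CKN}E,\quad\|H_0^{1/4}\Theta\|\le C(KN)^{1/4},\quad\la\psi,h_1\psi\ra\le CK .
\end{equation}
\end{enumerate}
\end{prop}

\noindent\textbf{Proof.}
Let $\lambda\ge KN$. Applying $\cT$ to the second identity of \eqref{rep}, and using \eqref{DXY}, we get
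\begin{equation}\label{BS}
 (g^{-1}J-AG_\lambda A)\xi=\zeta_0+M\xi,\qquad M:=\int_0^\infty e^{-\lambda t}(X_t+Y_t)dt,
\end{equation}
where $\zeta_0=\cT G_\lambda(H_N+\lambda)\Psi$. By \eqref{off}, $\|\zeta_0\|\le C\sqrt{N\lambda}$ and $\|M\|\le CN$.

1. Take $\lambda=e^{C_1N}$ with a large constant $C_1$. If $\lambda\eps^2>1$, then the definition of $\xi$ gives $\|\xi\|\le CNg/\eps\le C\sqrt\lambda$. If $\lambda\eps^2\le1$, then $\kappa(\lambda)\ge C_1N/(8\pi)$. By \eqref{inv} and \eqref{BS},
\[
 \|\xi\|\le\frac C{C_1N}\big(\sqrt{N\lambda}+N\|\xi\|\big),
\]
and again $\|\xi\|\le C\sqrt\lambda$. The bound on $H_0^{1/4}\Psi$ follows from \eqref{tail}, $\|\Psi\|\le1$, and
\begin{equation}\label{layer}
 \|H_0^{1/4}\Psi\|^2=\frac12\int_0^\infty E^{-1/2}\|\one(H_0>E)\Psi\|^2dE .
\end{equation}

2. Now take $\lambda=KN$, and put $P_k=\one(\cM'\le k)$ for real $k$. We split
\[
 L_t=L_t^>+L_t^<,\qquad L_t^>=L_t\one(h_3>R)\one(h_4>R),
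\]
and we write $M=M_0+M_1$, where $\la\zeta,M_0\xi\ra=\int_0^\infty e^{-\lambda t}\la L_t^>\zeta,SL_t^>\xi\ra dt$ for $\zeta,\xi\in\mathcal K$.

The operator $L_t^>$ maps the eigenspace $\cM'=k$ into the eigenspace $\sum_{j\ge5}\one(h_j>R)=k-2$, and the latter is preserved by $S$. Hence $M_0$ commutes with $\cM'$. By Lemma \ref{lem1} (2), with $\mu=1/(nt)$ as before,
\begin{equation}\label{M0}
 \|M_0P_k\|\le C\delta^{3/4}N\quad\hbox{for}\ \ k\le8\delta N .
\end{equation}
For any $\zeta\in\mathcal K$, Lemma \ref{lem1} (1) and \eqref{min} give
\[
 \int_0^\infty\|L_t^>\zeta\|^2dt\le CN\|\zeta\|^2,\qquad\int_0^\infty e^{-\lambda t}\|L_t^<\zeta\|^2dt\le\frac{CN^2R}\lambda\|\zeta\|^2=\frac{CNR}K\|\zeta\|^2 .
\]
Apart from $X_t$, every term of $M_1$ contains a factor $L_t^<$. Hence
\begin{equation}\label{M1}
 \|M_1\|\le CN\big(\sqrt{R/K}+N^{-1/2}\big).
\end{equation}
Furthermore, $Ae^{-tH_0}A_\tau$ commutes with $h_j$ for $j\notin\{1,2\}\cup\tau$. Thus $M$ changes $\cM'$ by at most two, and $P_kM_1=P_kM_1P_{k+2}$.

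The operator on the left of \eqref{BS} commutes with $P_k$. We apply $P_k$ to \eqref{BS}, and use \eqref{inv} with $\kappa(\lambda)\ge cN$. We fix $\delta$ so small that the term \eqref{M0} is absorbed by the left hand side. In view of \eqref{M1}, we obtain for $k\le8\delta N$,
\[
 \|P_k\xi\|\le C\sqrt K+\vartheta\|P_{k+2}\xi\|,\qquad\vartheta:=C\big(\sqrt{R/K}+N^{-1/2}\big).
\]
For large $K$ and $N$ we have $\vartheta\le e^{-C_0/\delta}$. Starting from $k=4\delta N$, we iterate this inequality $\lceil\delta N\rceil$ times. By (1),
\[
 \|P_{4\delta N}\xi\|\le2C\sqrt K+\vartheta^{\delta N}e^{C_0N}\le2C\sqrt K+1 .
\]

3. Let $\tilde\xi=P_{4\delta N}\xi$. On each $A_\tau(\xi-\tilde\xi)_\tau$ we have $\cM>4\delta N$. So \eqref{rep}, with $\lambda=KN$, gives
\[
 \Theta=\one(\cM\le4\delta N)G_\lambda\big[(H_N+\lambda)\Psi+\cT^*\tilde\xi\,\big].
\]
The first two bounds of \eqref{reg} follow from (2), exactly as in \eqref{tail} and \eqref{layer}. Let $E_0=N^{9/8}\ge\lambda$. Then $\one(H_0\le E_0)G_\lambda\le e^2\int_{1/E_0}^\infty e^{-t(H_0+\lambda)}dt$. By Proposition \ref{prop1},
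\[
 \la\psi,H_0\psi\ra\le C\lambda+C\int_{1/E_0}^\infty e^{-\lambda t}\la\tilde\xi,(D_t+X_t+Y_t)\tilde\xi\ra dt\le C\lambda+C(\log N+N)\|\tilde\xi\|^2 .
\]
This is at most $CKN$, which proves the last bound.
\qed

\section{Derivation of the Gross--Pitaevskii Equation}

Let $u$ be as in Theorem \ref{th1}. Constants may now depend on $C_u:=\sup_{[0,T]}\|hu\|_2$, which also bounds $\|u\|_\infty$ up to a constant. Put
\[
 p=|u(t)\ra\la u(t)|,\quad q=1-p,\quad\cN=\sum_{j=1}^Nq_j,\quad\cN'=\sum_{j=3}^Nq_j,\quad\Pi=\one(\cN'\le2\delta N).
\]
We shall often use
\begin{equation}\label{pb}
 \|w_{12}p_1\|\le C\|w\|_2,\qquad\|h^\alpha ph^{-\alpha}\|+\|h^\alpha qh^{-\alpha}\|\le C\ \ \hbox{for}\ \ 0\le\alpha\le1 .
\end{equation}
We first show that states with few excitations barely overlap with the part of $\Psi$ that Proposition \ref{prop2} does not control.

\begin{lem}\label{lem6}
There is $R\ge1$ such that $\|\Pi\,\one(\cM'>3\delta N)\|\le e^{-2C_0N}$ for all $N$ and all $t\in[0,T]$.
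\end{lem}

\noindent\textbf{Proof.}
Let $z=R/C_u\ge1$. Since $\|\one(h>R)u\|_2\le1/z$, the one-body operator $z^{\one(h>R)}(p+z^{-1}q)$ has norm at most $3$. Taking tensor powers, we get $\|z^{\cM'}z^{-\cN'}\|\le3^N$. Hence $\|\one(\cM'>3\delta N)\Pi\|\le3^Nz^{-\delta N}$, and it suffices to take $R$ large.
\qed
\vskip 0.05truein

We fix this $R$, a number $K\ge K_0(R)$, and $\theta\in(0,\delta)$. We also fix a smooth non-decreasing function $f$ on $[0,\infty)$ such that
\begin{equation}\label{f}
 f(0)=0,\qquad f=1\ \ \hbox{on}\ \ [\theta,\infty),\qquad xf'(x)\le\theta .
\end{equation}
Such a function exists because $\int_0^\theta dx/x=\infty$. Below, $C$ is independent of $K$ and $f$, while $C'$ may depend on them. The symbol $o(1)$ refers to $N\to\infty$ for fixed $K$ and $f$. It is uniform in $t\in[0,T]$ and in all $\Psi$ satisfying \eqref{K}.

For such a $\Psi$, let $\Theta$ and $\psi$ be given by \eqref{Th}. On $\Psi-\Theta$ we have $\cM'>3\delta N$. Proposition \ref{prop2} and Lemma \ref{lem6} therefore give
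\begin{equation}\label{good}
 Ng\|A\Pi\Psi\|\le C\|\Pi\xi\|\le C\sqrt K,\quad\|h_1^{1/4}\Pi(\Psi-\Theta)\|\le e^{-C_0N},\quad\|\Pi(\Psi-\psi)\|=o(1).
\end{equation}
Define $\phi(j)=N\big[f(\frac{j+2}N)-f(\frac{j+1}N)\big]$ for integers $j\ge0$, and $\phi(j)=0$ for $j<0$. By \eqref{f},
\begin{equation}\label{phi}
 0\le\phi(j)\le C',\qquad(j+1)\phi(j)\le\theta N,\qquad\phi(j)=0\ \ \hbox{for}\ \ j\ge\delta N .
\end{equation}
We abbreviate $\phi=\phi(\cN')$, which commutes with every operator acting on $x_1,x_2$. Finally, we set $\zeta:=p_1\phi\psi$, so that $\zeta=\Pi\zeta$. The next lemma produces the coupling constant $a$. Its first step tests the equation with a two-body corrector, as is customary in the GP regime \cite{ESY,JLP}.

\begin{lem}\label{lem7}
We have $(N-1)g\la\Psi,v^\eps_{12}\zeta\ra=a\la\psi,v^\ell_{12}\zeta\ra+o(1)$.
\end{lem}

\noindent\textbf{Proof.}
For $j\ge3$ we can write $\phi=p_j\phi(\cN'-q_j)+q_j\phi(\cN'-q_j+1)$, where $\cN'-q_j$ does not act on $x_j$. Using this for up to three indices, we deduce from \eqref{pb}, \eqref{Th} and \eqref{reg} that
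\begin{equation}\label{zeta}
 \la\zeta,H'\zeta\ra\le C'N,\qquad\|h_ih_jh_k\zeta\|\le C'N^4\ \ \hbox{for distinct}\ \ i,j,k .
\end{equation}

\emph{Step 1.} Let $\omega$ be the radial solution of $-2\Delta\omega=v^\eps-v^\ell$ which vanishes for $|x|\ge\ell$. Then $\omega'(r)=-\frac1{4\pi r}\int_{|x|<r}(v^\eps-v^\ell)dx$. It follows that $\omega\in W^{2,\infty}$ and
\begin{equation}\label{om}
 |\nabla\omega|\le\frac C{|x|},\qquad\|\omega\|_2\le C\ell,\qquad\omega=\frac1{4\pi}\log\frac\ell\eps+O(1)\ \ \hbox{for}\ \ |x|\le\eps .
\end{equation}
We claim that
\begin{equation}\label{ren}
 \big\la\Psi,(g^{-1}-\omega_{12})\,gv^\eps_{12}\zeta\big\ra=\la\Psi,v^\ell_{12}\zeta\ra+o(1).
\end{equation}
If $\ell=\eps$, then $\omega=0$ and there is nothing to prove. So let $\ell=N^{-20}$. We let $H_N$ act on all of $L^2(\R^{2N})$, and put $\pi_j=-i\nabla_j-\Omega x_j^\perp$. Then
\begin{equation}\label{comm}
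\begin{split}
 H_N(\omega_{12}\zeta)={}&\big[(g^{-1}-\omega)gv^\eps-v^\ell\big]_{12}\zeta+\omega_{12}H_0\zeta\\
 &-2i(\nabla\omega)_{12}\cdot(\pi_1-\pi_2)\zeta-g\sum_{\tau\ne\{1,2\}}v^\eps_\tau\,\omega_{12}\zeta .
\end{split}
\end{equation}
We take the scalar product with $\Psi$, and estimate the terms one by one. By the second bound of \eqref{one}, used in $x_1$ or in $x_2$, and by \eqref{zeta},
\begin{equation}\label{small}
 \|\omega_{12}\zeta\|+\|\omega_{12}h_j\zeta\|\le C'\ell N^4\quad\hbox{for all}\ \ j .
\end{equation}
Thus $\la H_N\Psi,\omega_{12}\zeta\ra$ and $\la\Psi,\omega_{12}H_0\zeta\ra$ are at most $C'\ell N^5$ in modulus.

Next, $|\nabla\omega|\le Cw\tilde w$, where $w=|x|^{-1/4}\one(|x|\le1)\in L^4$, and $\tilde w=|x|^{-3/4}\one(|x|\le\ell)$ satisfies $\|\tilde w\|_2\le C\ell^{1/4}$. By \eqref{one}, \eqref{reg} and \eqref{good}, the gradient term contributes at most
\[
 C\|h_1^{1/4}\Pi\Psi\|\,\ell^{1/4}\|h_1h_2\zeta\|\le C'N^{1/4}\ell^{1/4}N^4=o(1).
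\]

Finally, a pair $\tau\ne\{1,2\}$ contains an index $j\ge3$. By \eqref{one} and \eqref{small}, $\|A_\tau\omega_{12}\zeta\|\le C\|\omega_{12}h_j\zeta\|\le C'\ell N^4$. On the function $A_\tau\omega_{12}\zeta$ we have $\sum_{i\notin\tau}q_i\le\delta N+2\le2\delta N$, by \eqref{phi}. The symmetry of $\Psi$ and the first bound of \eqref{good} then give $g|\la\Psi,v^\eps_\tau\omega_{12}\zeta\ra|\le C'\ell N^3$. Summing over $\tau$, we obtain \eqref{ren}.

By \eqref{om} and \eqref{kl}, $g^{-1}-\omega=(N-1)/a+o(N)$ uniformly on the support of $v^\eps$. Since $Ng\|A\Pi\Psi\|\,\|A\zeta\|\le C'$, \eqref{ren} becomes
\begin{equation}\label{ren2}
 (N-1)g\la\Psi,v^\eps_{12}\zeta\ra=a\la\Psi,v^\ell_{12}\zeta\ra+o(1).
\end{equation}

\emph{Step 2.} It remains to replace $\Psi$ by $\psi$ on the right of \eqref{ren2}. Put $E_k=2^kN^{9/8}$ and $\Theta_k=\one(E_k<H_0\le2E_k)\Theta$ for $k\ge0$. We have $\|v^\ell\|_\infty\le CN^{40}$. By \eqref{good} and \eqref{reg}, we may discard $\Psi-\Theta$ and all $\Theta_k$ with $E_k>N^{90}$. There remain $O(\log N)$ values of $k$.

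Let $B=|v^\ell_{12}|^{1/2}$ and $\chi_k=\one(H'\le E_k/2)$. On $\chi_k\Theta_k$ we have $h_1+h_2\ge E_k/2$. We apply Lemma \ref{lem1} (1) and (3) in all $N$ variables, with $\mu=2E_k/N$ and $s=2/E_k$. Since $\mu\|\Theta_k\|^2\le CK$, we get
\[
 \|B\Theta_k\|\le C',\qquad\|B\chi_k\Theta_k\|\le C'N^{-3/8}.
\]
The projection $\chi_k$ commutes with $v^\ell_{12}$ and $p_1$. By \eqref{pb} and \eqref{zeta},
\begin{align*}
 |\la\Theta_k,v^\ell_{12}\zeta\ra|&\le C\|B\chi_k\Theta_k\|\,\|\zeta\|+C\|B\Theta_k\|\,\|(1-\chi_k)\zeta\|\\
 &\le C'\big(N^{-3/8}+\sqrt{N/E_k}\big).
\end{align*}
The sum over the remaining $k$ is $o(1)$.
\qed

\begin{lem}\label{lem8}
Let $Z=v^\ell_{12}-|u(x_1)|^2-|u(x_2)|^2$. Then $|\operatorname{Im}\la\psi,Zp_1\phi\psi\ra|\le C\theta\sqrt K+o(1)$.
\end{lem}

\noindent\textbf{Proof.}
On the range of $q_1$ we have $1\le\cN\le2(\cN'+1)$, and thus $\phi\le2\theta N/\cN$ by \eqref{phi}. The symmetry of $\psi$ then gives
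\begin{equation}\label{q}
 \|q_1\phi^{1/2}\psi\|^2=\|q_2\phi^{1/2}\psi\|^2\le2\theta .
\end{equation}
The number $\la p_1\psi,Zp_1\phi\psi\ra$ is real, and $q_1|u(x_2)|^2p_1=0$. So it suffices to bound
\begin{align*}
 \la q_1\psi,Zp_1\phi\psi\ra={}&\big\la q_1p_2\psi,(v^\ell*|u|^2-|u|^2)(x_1)\,p_1\phi\psi\big\ra+\la q_1p_2\psi,v^\ell_{12}p_1q_2\phi\psi\ra\\
 &-\la q_1\psi,|u(x_1)|^2p_1q_2\phi\psi\ra+\la q_1q_2\psi,v^\ell_{12}p_1\phi\psi\ra .
\end{align*}
The first term is $o(1)$, because $\ell\to0$ and $\{|u(t)|^2:0\le t\le T\}$ is compact in $L^2$. By \eqref{pb}, $\|p_2v^\ell_{12}p_1\|\le C$. Hence \eqref{q} bounds the second and third terms by $C\theta$.

For the last term, put $s=N^{-1/2}$, $U=e^{-s(h_1+h_2)}$ and $B=|v^\ell_{12}|^{1/2}$. By Lemma \ref{lem1} (3), \eqref{pb}, \eqref{avg} and \eqref{Th},
\[
 \|B(1-U)q_1q_2\psi\|^2\le Cs^{3/4}\la\psi,h_1h_2\psi\ra\le CN^{-3/8}N^{1/4}=o(1).
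\]
Up to $o(1)$, the last term is therefore $\mathrm I+\mathrm{II}$, where
\[
 \mathrm I=\la Uq_1q_2\psi,v^\ell_{12}p_1p_2\phi\psi\ra,\qquad\mathrm{II}=\la Uq_1q_2\psi,v^\ell_{12}p_1q_2\phi\psi\ra .
\]

\emph{Estimate of $\mathrm I$.} We symmetrize as in \cite{KP}. Let $\Xi=q_1q_2Uv^\ell_{12}(u\otimes u)\in L^2(\R^4)$ and $\Gamma=|\Xi\ra\la u\otimes u|$. By \eqref{one}, $\|\Gamma\|=\|\Xi\|_2\le Cs^{-1/2}$. On the other hand, the operator with integral kernel $\Xi$ has norm at most $\|u\|_\infty^2\|v\|_1$, so that $\|\Gamma_{12}^*\Gamma_{13}\|\le C$. Here $\Gamma_{ij}$ acts on $x_i,x_j$, and $\Gamma_{12}^*\Gamma_{13}=q_3\Gamma_{12}^*\Gamma_{13}q_2$.

The functions $\psi_1=\phi(\cN-2)^{1/2}\psi$ and $\psi_2=\phi(\cN)^{1/2}\psi$ are symmetric, and \eqref{phi} gives $\|q_1\psi_i\|^2\le2\theta$. We have $\mathrm I=\la\psi_1,\Gamma_{12}\psi_2\ra=\la q_1\psi_1,\frac1{N-1}\sum_{j\ge2}\Gamma_{1j}\psi_2\ra$. Expanding the square of the sum, we find
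\[
 |\mathrm I|^2\le2\theta\Big(\frac{C'}{sN}+C\|q_2\psi_2\|\,\|q_3\psi_2\|\Big)\le C\theta^2+o(1).
\]

\emph{Estimate of $\mathrm{II}$.} By \eqref{pb} and \eqref{q}, $|\mathrm{II}|\le C\sqrt\theta\,\|BUq_1q_2\phi^{1/2}\psi\|$. Let $\psi^{(k)}=q_1\cdots q_kp_{k+1}\cdots p_N\psi$, which is symmetric in $x_1,\dots,x_k$. We apply Lemma \ref{lem2} to $\psi^{(k)}$, with $\nu=|v^\ell|/\|v\|_1$ and $b=a^*$. Since $\binom{N-2}{k-2}=\frac{k-1}{N-1}\binom{N-1}{k-1}$, we get
\begin{align*}
 \|BUq_1q_2\phi^{1/2}\psi\|^2&=\sum_{k=2}^N\phi(k-2)\binom{N-2}{k-2}\|BU\psi^{(k)}\|^2\\
 &\le\frac C{N}\sum_{k=2}^N\phi(k-2)\binom{N-1}{k-1}\big\la\psi^{(k)},\big[(k-1)h_1+s^{-1}\big]\psi^{(k)}\big\ra\\
 &\le C\theta\la q_1\psi,h_1q_1\psi\ra+\frac{C'}{sN},
\end{align*}
where \eqref{phi} is used in the last line. By \eqref{pb} and \eqref{reg}, $\la q_1\psi,h_1q_1\psi\ra\le CK$. Hence $|\mathrm{II}|\le C\theta\sqrt K+o(1)$.
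\qed

\subsection{Proof of Theorem \ref{th1}}

We now combine Lemmas \ref{lem7} and \ref{lem8} with an approximation of the initial state.
\vskip 0.05truein

\noindent\textbf{Proof of Theorem \ref{th1}.}
\emph{Step 1.} Put $\Phi=iKN(H_N+iKN)^{-1}\Psi_{N,0}$, which satisfies \eqref{K}. We claim that
\begin{equation}\label{appr}
 \lim_{K\to\infty}\limsup_{N\to\infty}\|\Psi_{N,0}-\Phi\|=0 .
\end{equation}
Let $E=\sqrt K$ and $\varphi=\one(\cM\le4\delta N)\one(H_0\le EN)\Psi_{N,0}$. By the first condition of \eqref{init}, $\|(1-\Pi)\Psi_{N,0}\|\to0$ at $t=0$. Lemma \ref{lem6} then gives
\[
 \|\Psi_{N,0}-\varphi\|\le\|\one(H_0>EN)\Psi_{N,0}\|+o(1).
\]
We have $\|\cT\varphi\|\le CN\sqrt E$ by Lemma \ref{lem1} (1), and $\cM'\le4\delta N$ on $\cT\varphi$. It follows from \eqref{rep} and Proposition \ref{prop2} (2), applied to $\Phi$, that
\[
 |\la\varphi,H_N\Phi\ra|\le EN+CN\sqrt{EK}.
\]
Now $\Psi_{N,0}-\Phi=(iKN)^{-1}H_N\Phi$ has norm at most one. By the spectral theorem,
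\[
 \|\Psi_{N,0}-\Phi\|^2=\operatorname{Re}\la\Psi_{N,0},\Psi_{N,0}-\Phi\ra\le\|\Psi_{N,0}-\varphi\|+CK^{-1/4}.
\]
The second condition of \eqref{init} yields \eqref{appr}.

\emph{Step 2.} The function $\Psi=e^{-itH_N}\Phi$ satisfies \eqref{K} for all $t$. Let $\hat f=f(\cN/N)$. By \eqref{GP}, $i\partial_tp=[h-a|u|^2,p]$. The one-body operators $h_j$ thus cancel in the derivative of $\la\Psi,\hat f\Psi\ra$, and symmetry gives
\[
 \frac d{dt}\la\Psi,\hat f\Psi\ra=-\frac{iN}2\la\Psi,[Z_N,\hat f]\Psi\ra,\qquad Z_N:=(N-1)gv^\eps_{12}-a|u(x_1)|^2-a|u(x_2)|^2 .
\]
With $f_j=f((\cN'+j)/N)$, we have the identity
\[
 \hat f=f_2-\frac1N(p_1+p_2)\phi+p_1p_2(f_2-2f_1+f_0).
\]
The operator $f_2$ commutes with $Z_N$. The operator $f_2-2f_1+f_0$ has norm at most $C'N^{-2}$, and vanishes on the range of $1-\Pi$. Also $\|p_1\Pi Z_N\Psi\|\le C\sqrt K$, by \eqref{pb} and \eqref{good}. Using the last bound of \eqref{good}, we obtain
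\[
 \frac d{dt}\la\Psi,\hat f\Psi\ra=-2\operatorname{Im}\la\Psi,Z_Np_1\phi\Psi\ra+o(1)=-2\operatorname{Im}\la\Psi,Z_N\zeta\ra+o(1).
\]
By Lemma \ref{lem7} and \eqref{good}, $\la\Psi,Z_N\zeta\ra=a\la\psi,Z\zeta\ra+o(1)$. Lemma \ref{lem8} now gives
\begin{equation}\label{der}
 \Big|\frac d{dt}\la\Psi,\hat f\Psi\ra\Big|\le C\theta\sqrt K+o(1)\quad\hbox{uniformly on}\ \ [0,T].
\end{equation}

\emph{Step 3.} By \eqref{f}, we have $0\le f\le1$, $f(x)\le C'x$, and $x\le\theta+f(x)$ on $[0,1]$. In particular, \eqref{init} gives $\la\Psi_{N,0},\hat f\Psi_{N,0}\ra\to0$ at $t=0$. Moreover, $\|\Psi_N(t)-\Psi(t)\|=\|\Psi_{N,0}-\Phi\|$. Integrating \eqref{der}, we obtain for $0\le t\le T$,
\begin{align*}
 1-\la u(t),\gamma^{(1)}_{\Psi_N(t)}u(t)\ra&=\frac1N\la\Psi_N(t),\cN\Psi_N(t)\ra\\
 &\le\theta+CT\theta\sqrt K+4\|\Psi_{N,0}-\Phi\|+o(1).
\end{align*}
We let $N\to\infty$, then $\theta\to0$, and then $K\to\infty$. By \eqref{appr}, the left hand side tends to zero uniformly on $[0,T]$. Since $1-p_1\cdots p_k\le q_1+\dots+q_k$, it follows that $\la u^{\otimes k},\gamma^{(k)}_{\Psi_N(t)}u^{\otimes k}\ra\to1$ uniformly on $[0,T]$. For density matrices, this is equivalent to convergence to $|u^{\otimes k}\ra\la u^{\otimes k}|$ in trace norm, see \cite{KP}. Theorem \ref{th1} is proved.
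\qed

\end{document}
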